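\documentclass[a4paper,USenglish,thm-restate]{lipics-v2021}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\OPT}{\mathrm{OPT}}
\hideLIPIcs
\nolinenumbers
\title{An Approximation Scheme for Minimum-Weight Euclidean Steiner Spanners}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
The weight of Euclidean Steiner $(1+\eps)$-spanners has mostly been studied in the worst case. On an individual point set, the resulting bounds guarantee an approximation ratio of $O(\eps^{-1})$ in the plane and $\tilde O(\eps^{-(d+1)/2})$ in dimensions $d\geq 3$.

We give an approximation scheme that does not relax the stretch. For all fixed $d$, $\eps>0$, and $\delta>0$, it computes a Steiner $(1+\eps)$-spanner for $n$ points in $\mathbb{R}^d$ whose weight is at most $1+\delta$ times the minimum, in deterministic $n\,\mathrm{polylog}\,n$ time. In polynomial time, it also handles an individual distance bound of at least $(1+\eps)\|ab\|$ for every pair $a,b$. The scheme rests on a geometric theorem: by adding a $\delta$ fraction to the weight of an arbitrary network, one can simultaneously shorten all distances of stretch at least $1+\eps$ by a factor $1-\eta$, where $\eta$ is polynomial in $\eps\delta$. Hence the minimum weight of a Steiner spanner is continuous in the stretch, uniformly over all point sets.
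\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{network} $N$ is a connected finite union of line segments in $\mathbb{R}^d$. Its \emph{weight} $\|N\|$ is its total length, and $\dist_N(a,b)$ is the length of a shortest $ab$-path in $N$. It is a \emph{Steiner $t$-spanner} for a finite set $S\subset N$ if $\dist_N(a,b)\leq t\,\|ab\|$ for all $a,b\in S$. We may equally regard $N$ as a geometric graph, since placing a Steiner point at a crossing is free. This paper concerns the basic optimization problem for these objects: given $S$ and the \emph{stretch} $t=1+\eps$, find a Steiner $t$-spanner of minimum weight.

\subparagraph{Lightness.}
The \emph{lightness} of $N$ is $\|N\|/\|\MST(S)\|$. Le and Solomon~\cite{LS19} showed that spanners without Steiner points may need lightness $\Omega(\eps^{-d})$, and they began the study of how much Steiner points save. Bhore and T\'oth~\cite{BT21} proved a lower bound of $\Omega(\eps^{-d/2})$ with Steiner points, and an upper bound of $O(\eps^{-1}\log n)$ in the plane, which they later improved to $O(\eps^{-1})$~\cite{BT22}. For $d\geq3$, Le and Solomon~\cite{LS23} obtained $\tilde O(\eps^{-(d+1)/2})$. Every network containing $S$ has lightness at least $\frac12$, so these upper bounds are also approximation ratios. We know of no better published ratios for our problem.

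\subparagraph{Approximating the optimum.}
If no distance is constrained, we obtain the Euclidean Steiner tree problem, which is NP-hard~\cite{GGJ77} and admits approximation schemes~\cite{Arora98,Mitchell99,RS98}. Much less is known in the presence of stretch constraints. Without Steiner points, finding a minimum-weight spanner is NP-hard~\cite{CC13}. Le, Solomon, Than, T\'oth, and Zhang~\cite{LSTTZ24} came within a constant factor of that optimum, at the price of raising the stretch to $1+\eps\cdot2^{O(\log^*(d/\eps))}$. They pointed out the difficulty of controlling weight and stretch together with Arora's technique. The same authors gave bicriteria approximations in the single-source setting, with and without Steiner points~\cite{LSTTZ25}.

\subparagraph{Shortcuts.}
Every connected set of finite length can be extended to a set of bounded stretch whose length is larger by a constant factor. This is due to Jones~\cite{Jones90} and Kenyon and Kenyon~\cite{KK92} in the plane, and to Azzam and Schul~\cite{AS12} in $\mathbb{R}^d$. We need to understand a different regime, in which only a small fraction of the length may be added and the stretch may already be close to~$1$.

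\subparagraph{Our Contributions.}
Suppose that every pair $a,b\in S$ has a \emph{deadline} $D(a,b)\in[(1+\eps)\|ab\|,\infty]$. A network $N\supseteq S$ is \emph{feasible} if $\dist_N(a,b)\leq D(a,b)$ for all $a,b\in S$. Let $\OPT$ be the infimum weight of a feasible network. In Section~\ref{sec:ptas} we prove the following.

\begin{restatable}{theorem}{ptas}\label{thm:ptas}
Fix $d\geq2$ and $\eps,\delta\in(0,1]$. Given $n$ points in $\mathbb{R}^d$ and $t\geq1+\eps$, one can deterministically compute, in $n\,\mathrm{polylog}\,n$ time, a Steiner $t$-spanner of weight at most $1+\delta$ times the optimum. For arbitrary deadlines $D(a,b)\geq(1+\eps)\|ab\|$, one can compute a feasible network of weight at most $(1+\delta)\OPT$ in $O(n^4)$ time.
\end{restatable}

The constant factors and the exponent of $\log n$ depend on $d$, $\eps$, and $\delta$. The exponent of $n$ does not.

An algorithm that rounds coordinates and lengths needs some slack in the deadlines. Without Steiner points, slack can be expensive: an equilateral triangle needs two edges for stretch $2$, and three for any smaller stretch. In Section~\ref{sec:short} we show that Steiner points always make slack cheap.

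\begin{restatable}{theorem}{shortening}\label{thm:short}
For $d\geq2$ and $\eps,\delta\in(0,1]$, there is an $\eta=(\eps\delta/2)^{O_d(1)}$ with the following property. For every network $N$ in $\mathbb{R}^d$ and every $r>0$, there is a network $N'\supseteq N$ such that $\|N'\|\leq(1+\delta)\|N\|$ and
\[\dist_{N'}(a,b)\leq(1-\eta)\max\{\dist_N(a,b),\,(1+\eps)\|ab\|\}\]
for all $a,b\in N$ with $\|ab\|\geq r$.
\end{restatable}

In particular, for every $S$ and every $t\geq1+\eps$, lowering the stretch from $t$ to $(1-\eta)t$ increases the optimum weight by a factor of at most $1+\delta$. The main point is that $\eta$ depends neither on $N$ nor on $r$, although the detours of $N$ may occur at any number of scales.

\section{Preliminaries}\label{sec:pre}

Constants in $O(\cdot)$ depend only on $d$; those in $O_*(\cdot)$ may also depend on $\eps$ and $\delta$. Our algorithms run on a real RAM with square roots and the floor function. All paths are polygonal. The \emph{excess} of an $ab$-path $P$ is $\|P\|-\|ab\|$.

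\subparagraph{Short chords.}
Bhore and T\'oth~\cite{BT21} exploit the fact that most of a path of small excess runs in nearly the same direction. A local form of this fact shows that a short chord can remove part of the excess of any path.

\begin{lemma}\label{lem:chord}
Let $P$ be a path of excess $X$, and let $m\geq2$ be an integer. Then $P$ has a subpath of length $2\|P\|/m$ and excess at least $X/(4m^3)$.
\end{lemma}
\begin{proof}
Divide $P$ into $m$ parts of length $h=\|P\|/m$, with displacement vectors $v_1,\ldots,v_m$. Let $g$ be the largest excess of a union of two consecutive parts. We may assume $g<h$. From $\|v_i\|\leq h$ and $\|v_i+v_{i+1}\|\geq2h-g$, we get $\|v_i\|\geq h-g$ and $\|v_i-v_{i+1}\|^2\leq4h^2-(2h-g)^2\leq4hg$. Therefore
\begin{align*}
\|P\|^2-\|P\|X\geq\Big\|\sum_i v_i\Big\|^2
&=m\sum_i\|v_i\|^2-\sum_{i<j}\|v_i-v_j\|^2\\
&\geq m^2(h-g)^2-2m^4hg\geq\|P\|^2-4m^3\|P\|g.\qedhere
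\end{align*}
\end{proof}

\subparagraph{The analyst's traveling salesman theorem.}
For a dyadic cube $Q$, let $\ell(Q)$ be its side length, and let $3Q$ be the concentric closed cube of side $3\ell(Q)$. For a bounded set $E$, let $\beta_E(Q)$ be the infimum of all $\beta\geq0$ such that $E\cap3Q$ lies within distance $\beta\,\ell(Q)$ of a line. Put $J(E)=\sum_Q\beta_E(Q)^2\ell(Q)$, where the sum is over all dyadic cubes.

\begin{theorem}[Jones~\cite{Jones90}, Okikiolu~\cite{Oki92}]\label{thm:jones}
Every network $N$ satisfies $J(N)=O(\|N\|)$. Conversely, every finite set $E\subset\mathbb{R}^d$ lies in a connected set of length $O(\diam(E)+J(E))$.
\end{theorem}

\subparagraph{Switching between nearby strands.}
The next lemma provides a crude bound on the stretch at small cost. Its proof pays for new segments from a shrinking tree of clusters, an idea from the analysis of light spanners~\cite{BLW19,LS23}. It also uses spanning trees with many leaves; cf.~\cite{KW91}.

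\begin{lemma}\label{lem:quasi}
For $\delta\in(0,1]$, there is a $T=(2/\delta)^{O(1)}$, $T\geq2$, with the following property. For every network $N$ and $r>0$, there is a network $N^+\supseteq N$ such that $\|N^+\|\leq(1+\delta)\|N\|$ and $\dist_{N^+}(x,y)\leq T\max\{\|xy\|,r\}$ for all $x,y\in N$.
\end{lemma}
\begin{proof}
Let $\lambda=\Theta(1/\delta)$ be sufficiently large, and put $\ell_i=(4\lambda)^ir$. We construct networks $N=N_0\subseteq N_1\subseteq\cdots$ and trees $\Gamma_i$ drawn in $N_i$, whose weight counts overlaps with multiplicity. We maintain that every point of $N$ is within distance $\ell_i$ of $\Gamma_i$ in $N_i$. To obtain $\Gamma_0$, open the cycles of $N$ by splitting vertices. Then $\Gamma_0$ covers $N$ and has weight $\|N\|$.

In step $i$, put $\ell=\ell_i$ and $R=\lambda\ell$. If $\|\Gamma_i\|\leq3R$, stop. Otherwise, repeatedly cut off subtrees of weight between $R$ and $2R$, subdividing edges as needed, so as to partition $\Gamma_i$ into \emph{clusters}: edge-disjoint subtrees of weight in $[R,3R]$. Let $K$ be the graph in which two clusters are adjacent if their Euclidean distance is at most $3\ell$. The \emph{link} of an edge of $K$ is a shortest segment between its clusters. Fix a spanning tree $K_0$ of $K$ whose links have length zero. Let $B$ be the set of clusters incident to an edge outside $K_0$. If $B=\emptyset$, we change nothing.

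Otherwise, let $K_1$ be a spanning tree of $K$ with the maximum number $p$ of leaves. We claim that $|B|\leq11p$. At most $10p$ vertices of $K_1$ are within distance two of a vertex whose degree in $K_1$ is not $2$. Let $v$ be any other vertex, and suppose that $vu\in K\setminus K_1$. Let $v,z,z'$ be the first vertices of the $vu$-path in $K_1$. Exchanging $zz'$ for $vu$ increases the number of leaves: it gains $z$ if $z'=u$, and otherwise it gains $z,z'$ and loses at most $u$. This is impossible, so $v$ has degree $2$ in $K$. If $v\in B$, then $v$ is one of the at most $p$ leaves of $K_0$. The claim follows.

Add the links of $K_1\setminus K_0$ to the network; there are at most $|B|$ of them. Next, consider all cubes of side $14R$ with corners in $7R\,\mathbb{Z}^d$. For each cube, take the subgraph of $K$ induced by the clusters of $B$ contained in it, and add the links of a breadth-first spanning forest. This adds $O(|B|)$ links in total. The forests have depth $O(\lambda^d)$, because clusters that meet a common set of diameter $3\ell$ are pairwise adjacent. Any two adjacent clusters lie in a common cube. Hence, whether or not $B$ is empty, points in equal or adjacent clusters are now at distance $O(\lambda^dR)$. By the invariant,
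\begin{equation}\label{eq:step}
\dist_{N_{i+1}}(x,y)=O(\lambda^{d+1}\ell_i)\qquad\text{for all }x,y\in N\text{ with }\|xy\|\leq\ell_i.
\end{equation}

If $B\neq\emptyset$, form $\Gamma_{i+1}$ by joining the non-leaf clusters of $K_1$ with their links in $K_1$. Every point of $N$ is within distance $\ell+3R+3\ell\leq\ell_{i+1}$ of this tree, and $\|\Gamma_i\|-\|\Gamma_{i+1}\|\geq pR-3\ell|B|\geq|B|R/12$. Step $i$ adds weight $O(|B|\ell)$, so all steps together add $O(\|N\|/\lambda)\leq\delta\|N\|$. When the process stops, all distances between points of $N$ are $O(\lambda\ell_i)$. Together with~\eqref{eq:step}, this gives $T=O(\lambda^{d+2})$.
\end{proof}

\subparagraph{Unions of few paths.}
We also use a standard observation on distance preservers; cf.~\cite{CE06}.

\begin{lemma}\label{lem:few}
Let $U$ be the union of $m$ paths. There is a geometric graph of weight at most $\|U\|$, with $O(m^2)$ vertices in $U$ and $O(m^3)$ edges, that joins the ends of each path by a path of no greater length.
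\end{lemma}
\begin{proof}
Replace the paths by shortest paths in $U$, breaking ties by a generic perturbation of the edge lengths. Any two of them are disjoint or intersect in a subpath. Mark the ends of the paths and of these intersections. In the union of the new paths, unmarked points have degree two, and marked points have degree at most $2m$. Straighten each arc between marked points.
\end{proof}

\section{Shortening a Network}\label{sec:short}

\shortening*

Put $\xi=\eps/4$. A simple path $P$ in $N$ is \emph{curved} if its excess is at least $\xi\|P\|$. The \emph{gain} of an $ab$-path $P\subseteq N$ is $\|P\|-\dist_{N'}(a,b)\geq0$. It is at least the sum of the gains of any nonoverlapping subpaths of $P$, and adding segments to $N'$ cannot decrease it.

A curved path $P$ \emph{belongs to} the dyadic cube $Q$ of side $\ell$ if it starts in $Q$ and $\ell/2<\|P\|\leq\ell$. In this case $P\subset3Q$, and the excess of $P$ is at least $\xi\ell/2$. Let $\mathcal{Q}$ be the finite family of dyadic cubes that meet $N$ and satisfy $r\leq\ell(Q)\leq2\|N\|$. We will show the following.

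\begin{lemma}\label{lem:gain}
There is an $\eta=(\eps\delta/2)^{O(1)}$ and a network $N'\supseteq N$ with $\|N'\|\leq(1+\delta)\|N\|$ in which every curved path that belongs to a cube $Q\in\mathcal{Q}$ has gain at least $\eta\,\ell(Q)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
We may assume $\eta\leq\xi$. Let $P$ be a shortest $ab$-path in $N$. If $P$ is curved, it belongs to a cube of $\mathcal{Q}$ and gains at least $\eta\|P\|$. Otherwise, $\|P\|\leq\|ab\|/(1-\xi)\leq(1-\xi)(1+\eps)\|ab\|$.
\end{proof}

To prove Lemma~\ref{lem:gain}, we start with the network $N^+$ and the constant $T$ that Lemma~\ref{lem:quasi} gives for $\delta/4$. Writing $\rho=\dist_{N^+}$, we have
\begin{equation}\label{eq:switch}
\rho(x,y)\leq Tu\qquad\text{for all }x,y\in N\text{ with }\|xy\|\leq u.
\end{equation}
This holds for all $u$ above a threshold that we may choose without affecting $T$. We use it only for finitely many values $u>0$, and choose the threshold below all of them.

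We divide $\mathcal{Q}$ into \emph{flat}, \emph{dense}, and \emph{bent} cubes, and spend weight at most $\delta\|N\|/4$ on each class. Throughout, $\ell$ denotes the side of the cube $Q$ under consideration.

\subsection{Flat Cubes}

Let $R$ be the smallest power of two with $R\geq16\sqrt d\,T$. Let $k=\Theta(\delta^{-1}\log R)$ be a sufficiently large integer, and put
\[\kappa=\frac{\xi}{32T},\qquad\sigma=\frac{\kappa}{k},\qquad w=\frac{\xi\sigma}{40T}.\]
Let $Q^*$ be the dyadic cube of side $R\ell$ that contains $Q$. The cube $Q$ is \emph{flat} if $N\cap3Q^*$ lies within distance $w\ell$ of some line. Fix such a line, identify it with $\mathbb{R}$, and let $\pi$ be the orthogonal projection onto it. Then $\|yz\|\leq|\pi(y)-\pi(z)|+2w\ell$ for all $y,z\in N\cap3Q^*$.

Divide the line into \emph{windows} of length $\sigma\ell$, and group them into \emph{blocks} of $k$ consecutive windows. A window is \emph{slow} if there are points $y,z\in N\cap3Q$ that project to its two ends and satisfy $\rho(y,z)\geq(1+\xi/2)\sigma\ell$. To \emph{treat} $Q$, pick one slow window in each block that has one, and add the corresponding segment $yz$. This adds $O(1/\kappa)$ segments, of total weight $O(\ell/k)$.

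\begin{lemma}\label{lem:flat}
Let $Q$ be a flat cube.
\begin{enumerate}
\item A curved path $P$ that belongs to $Q$ gains at least $\xi\ell/8$ already in $N^+$, or $\pi(P)$ covers a block with a slow window.
\item If $Q$ has a slow window and is treated, then every curved path that belongs to $Q$ gains at least $\xi\sigma\ell/4$. So does every path in $N$ of length $R\ell$ whose midpoint lies in $3Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $a,b$ be the ends of $P$, and suppose that no block between $\pi(a)$ and $\pi(b)$ has a slow window. Choose $a',b'\in P$ that project to the respective ends of the union of these blocks. If there is no such block, let $a'=b'$ project to the midpoint of $\pi(a)$ and $\pi(b)$. By~\eqref{eq:switch}, both $\rho(a,a')$ and $\rho(b,b')$ are at most $2T\kappa\ell=\xi\ell/16$. Each end of a window between $\pi(a')$ and $\pi(b')$ is the projection of a point of $P$. Summing over these windows yields
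\[\rho(a',b')\leq(1+\xi/2)\|ab\|\leq(1-\xi/2)\|P\|\leq\|P\|-\xi\ell/4.\]
Thus $\rho(a,b)\leq\|P\|-\xi\ell/8$.

(2) Consider a path in $N\cap3Q^*$ whose projection covers a picked window, with segment $yz$. It contains points $y',z'$ with $\pi(y')=\pi(y)$ and $\pi(z')=\pi(z)$. By~\eqref{eq:switch}, its subpath between them has length at least $\rho(y',z')\geq(1+\xi/2)\sigma\ell-4Tw\ell$. Using $yz$, the distance from $y'$ to $z'$ is at most $\sigma\ell+2w\ell+4Tw\ell$. The gain is at least $\xi\sigma\ell/2-10Tw\ell=\xi\sigma\ell/4$. With~(1), this settles the curved paths.

Now take a path of length $R\ell$ with ends $p,q$ and midpoint $x\in3Q$. It lies in $3Q^*$. The interval $I$ of radius $3\sqrt d\,\ell$ around $\pi(x)$ contains all picked windows. If $\pi(p)$ and $\pi(q)$ lie on opposite sides of $I$, the previous paragraph applies. If one of them, say $\pi(p)$, lies in $I$, then $\rho(p,x)\leq4\sqrt d\,T\ell\leq R\ell/4$, so half of the path gains at least $R\ell/4$. Finally, suppose that both lie on the same side of $I$, and that $\pi(p)$ is the closer one. The half from $x$ to $q$ contains a point $p'$ with $\pi(p')=\pi(p)$. The subpath from $p$ to $p'$ gains at least $R\ell/2-2Tw\ell\geq R\ell/4$.
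\end{proof}

We cannot afford to treat every flat cube. Process them in order of increasing size. Let $U(Q)$ be the union of $3Q'$ over all treated cubes $Q'$ with $\ell(Q')\leq\ell/(8R)$. Treat $Q$ if it has a slow window and $(N\cap3Q)\setminus U(Q)$ has length at least $\ell/4$.

\begin{lemma}\label{lem:select}
This procedure adds weight at most $\delta\|N\|/4$. Every curved path that belongs to a flat cube gains $\Omega(\xi\sigma\ell/R)$.
\end{lemma}
\begin{proof}
Fix a point $x$. The sides of the treated cubes $Q$ with $x\in3Q\setminus U(Q)$ differ by a factor of less than $8R$, so there are $O(\log R)$ such cubes. Hence the sides of all treated cubes sum to $O(\|N\|\log R)$. The added weight is $O(\|N\|k^{-1}\log R)\leq\delta\|N\|/4$.

Let $P$ belong to a flat cube $Q$. By Lemma~\ref{lem:flat}, we may assume that $Q$ has a slow window but is not treated. As $P$ is simple, more than half of it lies in $U(Q)$. Discard the first and last $\ell/16$ of $P$. At least $\|P\|/4$ of the remaining length lies in $U(Q)$. Each of these points lies in $3Q'$ for a treated cube $Q'$ with $R\,\ell(Q')\leq\ell/8$. It is therefore the midpoint of a subpath of $P$ of length $R\,\ell(Q')$, which gains at least a $\xi\sigma/(4R)$ fraction of its length. By the Vitali covering lemma, some disjoint family of these subpaths has total length at least $\|P\|/20$.
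\end{proof}

\subsection{Dense and Bent Cubes}

If $Q$ is not flat, then $\beta_N(Q^*)\geq w/R$. Each $Q^*$ arises from at most $R^d$ cubes $Q$, so Theorem~\ref{thm:jones} gives
\begin{equation}\label{eq:nonflat}
\sum_{Q\text{ not flat}}\ell(Q)\leq A\|N\|,\qquad\text{where }A=\Theta(R^{d+1}/w^2).
\end{equation}
Let $M$ be large and $\zeta\leq\frac12$; both are specified below. A cube $Q\in\mathcal{Q}$ that is not flat is \emph{dense} if $N\cap3Q$ contains more than $M/\zeta$ points at pairwise distance at least $\zeta\ell$. Otherwise it is \emph{bent}.

\begin{lemma}\label{lem:dense}
With segments of total weight $O(\kappa^{-2d}M^{-1}\log(1/\zeta))\,\|N\|$, one can ensure that every curved path that belongs to a dense cube gains at least $\xi\ell/4$.
\end{lemma}
\begin{proof}
For each dense cube, add the complete graph on a maximal $\kappa\ell$-separated subset of $N\cap3Q$. Its weight is $O(\kappa^{-2d}\ell)$. Any $a,b\in N\cap3Q$ are now at distance at most $\|ab\|+4T\kappa\ell=\|ab\|+\xi\ell/8$, which gives the required gain.

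It remains to bound the sum of the sides of the dense cubes. Let $E\subset N\cap3Q$ witness that $Q$ is dense. Every connected set containing $E$ has length at least $|E|\zeta\ell/2>M\ell/2$. By Theorem~\ref{thm:jones}, $M\ell=O(\ell+J(E))$. The cubes of side $2^j\ell$, $j\geq1$, contribute $O(2^{-j}\ell)$ to $J(E)$. Cubes of side less than $\zeta\ell/(3\sqrt d)$ contribute nothing. Since $\beta_E\leq\beta_N$ and $M$ is large,
\[M\ell=O\Big(\sum_{Q'}\beta_N(Q')^2\ell(Q')\Big),\]
where $Q'$ ranges over the cubes with $\zeta\ell/(3\sqrt d)\leq\ell(Q')\leq\ell$ and $3Q'\cap3Q\neq\emptyset$. A given $Q'$ occurs for $O(\log(1/\zeta))$ cubes $Q$. Thus the sides of the dense cubes sum to $O(M^{-1}\log(1/\zeta)J(N))$, and $J(N)=O(\|N\|)$.
\end{proof}

\begin{lemma}\label{lem:bent}
Let $m\geq2$ be an integer, and let $\zeta=\xi/(256Tm^3)$. With segments of total weight $O(AM^2\kappa^{-2}m^{-1})\,\|N\|$, one can ensure that every curved path that belongs to a bent cube gains at least $\xi\ell/(64m^3)$.
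\end{lemma}
\begin{proof}
Let $Q$ be bent, and let $Z$ be a maximal $\zeta\ell$-separated subset of $N\cap3Q$, so that $|Z|\leq M/\zeta$. Take a grid whose cells have diameter $\kappa\ell$. Call a point of $Z$ a \emph{portal} if it is within distance $\zeta\ell$ of a grid hyperplane. Under a random shift of the grid, this has probability $O(\zeta/\kappa)$. We can therefore fix a shift with $O(M/\kappa)$ portals. Note that this bound does not involve $\zeta$.

For each pair of portals with $\|pq\|+\xi\ell/8\leq\rho(p,q)\leq2\ell$, apply Lemma~\ref{lem:chord} to a shortest $pq$-path in $N^+$, and add the chord of the resulting subpath. The chord has length at most $4\ell/m$, and it shortens that path by at least $g=\xi\ell/(32m^3)$. The bound on the total weight follows from~\eqref{eq:nonflat}.

Let $P$ belong to $Q$, and consider its initial and final subpaths of length $\xi\ell/16=2T\kappa\ell$. If one of them stays in a single cell, it gains at least $T\kappa\ell=\xi\ell/32$ by~\eqref{eq:switch}. Otherwise they contain points $y$ and $z$, respectively, on grid hyperplanes. The subpath $P_{yz}$ has excess at least $\xi\ell/2-4\cdot\xi\ell/16=\xi\ell/4$. There are portals $p$ and $q$ within distance $\zeta\ell$ of $y$ and $z$, and $\rho(p,q)\leq\|P_{yz}\|+2T\zeta\ell\leq2\ell$. If no chord was added for $p,q$, then
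\[\rho(p,q)<\|pq\|+\xi\ell/8\leq\|P_{yz}\|+2\zeta\ell-\xi\ell/8.\]
In either case, $\dist_{N'}(p,q)\leq\|P_{yz}\|+2T\zeta\ell-g$. Hence $P_{yz}$ gains at least $g-4T\zeta\ell=g/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
Given $M$, choose $m=\Theta(AM^2/(\kappa^2\delta))$ so that Lemma~\ref{lem:bent} adds weight at most $\delta\|N\|/4$. This determines $\zeta$, and $\log(1/\zeta)=O(\log(2M/(\eps\delta)))$. Consequently, for a sufficiently large $M=(2/(\eps\delta))^{O(1)}$, Lemma~\ref{lem:dense} also adds at most $\delta\|N\|/4$. Let $N'$ consist of $N^+$ and the segments from Lemmas~\ref{lem:select}--\ref{lem:bent}. Its weight is at most $(1+\delta)\|N\|$, and all three lemmas give gains of at least $(\eps\delta/2)^{O(1)}\ell$.
\end{proof}

\section{The Approximation Scheme}\label{sec:ptas}

Put $W=\|\MST(S)\|\leq2\,\OPT$. Let $T$ and $\eta\leq\eps/4$ be given by Lemma~\ref{lem:quasi} and Theorem~\ref{thm:short}. Let $\mu$ be the shortest-path metric of the complete graph on $S$ with edge weights $\min\{D(a,b),T\|ab\|\}$. Then
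\[(1+\eps)\|ab\|\leq\mu(a,b)\leq\min\{D(a,b),\,T\|ab\|\}.\]
Take a feasible network of weight at most $(1+\delta)\OPT$, and let $r$ be the minimum distance in $S$. After an application of Lemma~\ref{lem:quasi}, its distances on $S$ are bounded by $\mu$. Theorem~\ref{thm:short} then gives a network $N^*$ with
\begin{equation}\label{eq:star}
\|N^*\|\leq(1+\delta)^3\,\OPT,\qquad\dist_{N^*}(a,b)\leq(1-\eta)\mu(a,b)\quad\text{for all }a,b\in S.
\end{equation}
The network $N^*$ appears only in the analysis.

\subparagraph{Demands.}
The slack in~\eqref{eq:star} lets us restrict attention to a light set of pairs. For a graph $H$ on $S$, write $\mu(H)=\sum_{e\in H}\mu(e)$.

\begin{lemma}\label{lem:demands}
One can compute a $(1+\eta/4)$-spanner $H$ of $(S,\mu)$ with $\mu(H)=O_*(W)$ and the following property. For all $K\geq1$, a cube of side $s$ contains $O((KT/\eta)^{2d})$ edges $e\in H$ with $s/2\leq K\mu(e)\leq s$. The running time is $O_*(n^4)$. If $D(a,b)=t\|ab\|$ for all pairs, it is $O_*(n\log n)$, and $|H|=O_*(n)$.
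\end{lemma}
\begin{proof}
Put $\gamma=\eta/32$. The metric $\mu$ has doubling dimension $O(\log T)$. The greedy $(1+\gamma)$-spanner of a metric of doubling dimension $\lambda$ has lightness $\gamma^{-O(\lambda)}$~\cite{BLW19}, and it can be computed in $O(n^4)$ time. This gives a $(1+\gamma)$-spanner $H_0$ with $\mu(H_0)=O_*(W)$. For uniform stretch, $\mu$ is a multiple of the Euclidean metric. In that case, a $(1+\gamma)$-spanner with $O_*(n)$ edges and lightness $O_*(1)$ can be computed in $O_*(n\log n)$ time~\cite{GLN02}.

For each integer $j$, take a grid with cells of diameter $\gamma2^j/T$. Among the edges $e\in H_0$ with $2^j\leq\mu(e)<2^{j+1}$, keep one for each pair of cells that they connect. The resulting graph $H$ has the packing property.

We prove by induction on $\mu(x,y)$ that $H$ has an $xy$-path of length at most $(1+8\gamma)\mu(x,y)$. Let $ab$ be an edge of a shortest $xy$-path in $H_0$, and let $a'b'$ be the edge kept in its place. Then $\mu(a,a')$ and $\mu(b,b')$ are at most $\gamma\mu(a,b)<\mu(x,y)$. By induction, $H$ has an $ab$-path of length at most $4\gamma\mu(a,b)+\mu(a',b')\leq(1+6\gamma)\mu(a,b)$. Finally, $(1+\gamma)(1+6\gamma)\leq1+8\gamma$.
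\end{proof}

We call the edges of $H$ \emph{demands}. A set of segments \emph{meets} the demand $e=ab$ if it contains an $ab$-path of length at most $(1-\eta/4)\mu(e)$. One way to meet $e$ is to \emph{buy} it, that is, to add the segment $ab$, whose weight is at most $\mu(e)$. The rest of the section proves the following lemma.

\begin{lemma}\label{lem:dp}
In $|H|(\log n)^{O_*(1)}$ time, one can compute segments of total weight at most $\|N^*\|+2\delta W$ that meet all demands.
\end{lemma}

\ptas*
\begin{proof}
Apply Lemmas~\ref{lem:demands} and~\ref{lem:dp}. The resulting segments join any $a,b\in S$ by a path of length at most $(1-\eta/4)(1+\eta/4)\mu(a,b)\leq D(a,b)$. So the component containing $S$ is feasible. By~\eqref{eq:star}, its weight is at most $(1+11\delta)\OPT$. Replace $\delta$ by $\delta/11$.
\end{proof}

\subsection{The Dynamic Program}

We use a hierarchy of boxes with portals, following Arora~\cite{Arora98}, and we pay for modifications from the weight of a light spanner, following Rao and Smith~\cite{RS98}. The program has parameters $K$, $M=O_*(1)$ and $L=O_*(\log n)$, which are fixed in this order at the end of the section. They are unrelated to the parameters of Section~\ref{sec:short}.

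\subparagraph{Levels and boxes.}
Fix $o\in S$, and let $\Delta=\max_{a\in S}\|oa\|\leq W$. Buy all demands with $\mu(e)\leq\delta\Delta/n^2$, at total cost at most $\delta W$, and remove them from $H$. Put $s_0=8KT\Delta$ and $s_i=(2/3)^is_0$. The \emph{level} of a demand $e$ is the index $i\geq0$ with $s_{i+1}<K\mu(e)\leq s_i$. All levels are at most some $h=\Theta(\log(KTn/\delta))$. Let $w_i$ be the largest number of the form $s_0/2^j$ that is at most $s_i/L$. The grids $G_i=w_i\mathbb{Z}^d$ are nested.

Translate $S$ so that $o$ is the center of the \emph{root} $[0,s_0)^d$. A \emph{box of level $i$} is a half-open axis-parallel box with corners in $G_i$ and side lengths in $[s_i/3,s_i]$; the level is part of its description. A \emph{split} cuts each side longer than $s_{i+1}$ in its middle third, by a hyperplane whose coordinate is a multiple of $w_i$. This produces at most $2^d$ \emph{children}, which are boxes of level $i+1$.

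Let $B$ be a box of level $i$. A demand with both ends in $B$ is \emph{due} at $B$ if its level is $i$, and it is \emph{waiting} at $B$ if its level is larger. A box without waiting demands is a \emph{leaf}. By Lemma~\ref{lem:demands}, we may take $M$ so large that at most $M$ demands are due at any box.

\subparagraph{Subproblems.}
A \emph{request} at $B$ is a triple $(p,q,\lambda)$, where $p,q\in G_i$ lie in the closure $\overline B$, and $\lambda\leq s_0$ has the form $w_h(1+1/L)^j$ with $j\geq0$ an integer. It asks for a $pq$-path of length at most $\lambda$. A \emph{subproblem} consists of a box $B$ and at most $CM$ requests, where $C$ is a sufficiently large constant that depends on $d$. A \emph{move} for the subproblem consists of
\begin{itemize}
\item a split of $B$ and a subproblem for each child, unless $B$ is a leaf; and
\item a geometric \emph{local graph} with at most $CM^3$ edges, whose vertices are points of $G_{i+1}\cap\overline B$ or ends of demands due at $B$.
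\end{itemize}
For each request $(p,q,\lambda)$ of a child, add a virtual edge $pq$ of length $\lambda$ to the local graph. The move is \emph{valid} if the resulting graph satisfies all requests at $B$ and meets all demands due at $B$. Its \emph{cost} is the sum of the weight of the local graph, the values of the children's subproblems, and the cost of buying all waiting demands whose ends lie in different children. The \emph{value} of a subproblem is the minimum cost of a valid move, or $\infty$ if there is none.

By induction, a subproblem of finite value yields segments of at most that weight which satisfy its requests and meet all demands that are due or waiting at its box. We return the solution for the root with no requests.

Each demand lies in $O(L^{2d})$ boxes per level. So the lists of due and waiting demands have total size $O(|H|hL^{2d})$. All boxes with empty lists are leaves, and we solve them when they are needed. A box has $(\log n)^{O_*(1)}$ subproblems and moves. The total running time is $|H|(\log n)^{O_*(1)}$.

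\subsection{A Cheap Sequence of Moves}

The next lemma completes the proof of Lemma~\ref{lem:dp}.

\begin{lemma}\label{lem:structure}
For suitable $K$, $M$, and $L$, the value of the root is at most $\|N^*\|+\delta W$.
\end{lemma}
\begin{proof}
For each demand $e$, fix a path $P_e$ in $N^*$ between its ends with $\|P_e\|\leq(1-\eta)\mu(e)$. All these paths lie in the root. We first decompose them along a tree of boxes, and then round the decomposition to obtain moves.

\subparagraph{The decomposition.}
Every box $B$ of the tree receives a \emph{region} $B^\circ\subseteq\overline B$, which is a closed, possibly empty, axis-parallel box. It also inherits a collection of \emph{pieces}: subpaths of the paths $P_e$ that lie in $B^\circ$. Pieces of different demands are counted separately, even if they overlap. Some demands will be \emph{abandoned}. We maintain that each demand that is due or waiting at $B$ is abandoned or has $P_e\subseteq B^\circ$. The region of the root is its closure, and it inherits no pieces.

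Consider a box $B$ of level $i$, and put $s=s_i$. First, add $P_e$ as a new piece for every due demand $e$ that is not abandoned. An end of a piece is \emph{original} if it is an end of the path $P_e$ from which the piece comes. Let $X$ be the total length of the pieces, and let $\tau$ be the number of original ends.

\emph{Clearing.} If $X+\tau s\geq Ms$, we \emph{clear} $B$. Put $k=\lceil M^{1/(2d+1)}\rceil$, and place $k^d$ hubs in $B$ so that each point of $\overline B$ is within distance $O(s/k)$ of a hub. The local graph consists of all segments between hubs, and a segment from each end of a piece to its nearest hub. We route each piece through the hubs of its two ends, and then remove all pieces.

\emph{Leaves.} If $B$ is a leaf and has not been cleared, we route its pieces in the local graph given by Lemma~\ref{lem:few}.

\emph{Splitting.} Suppose that $B$ is not a leaf. Now let $X$ denote the length of the remaining pieces, so that $X<Ms$. Consider a direction $j$ that must be cut. There are $\Omega(s/w_i)$ admissible coordinates $g$. For a random one, the expected length of the pieces in the slab $|x_j-g|\leq w_i$ is $O(Xw_i/s)$. A path $P_e$ meets this slab with probability $O((\mu(e)+w_i)/s)$. By Markov's inequality, we can fix $g$ so that the pieces have length $O(Xw_i/s)$ in the slab, and the waiting demands whose paths meet the slab have total $\mu$-weight
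\begin{equation}\label{eq:abandon}
O\Big(\sum_{e\text{ waiting at }B}\mu(e)\,\frac{\mu(e)+w_i}{s}\Big).
\end{equation}
Abandon these demands.

The integral over $c$ of the number of crossings between the pieces and the hyperplane $x_j=c$, for $|c-g|\leq w_i$, is at most the length of the pieces in the slab. Hence there are $g^-\in(g-w_i,g)$ and $g^+\in(g,g+w_i)$ whose hyperplanes are crossed $O(X/s)=O(M)$ times. We choose them in general position, and in particular distinct from all coordinates chosen earlier.

Do this for every direction that must be cut, split $B$ at the coordinates $g$, and cut the pieces at all the hyperplanes $x_j=g^\pm$. A part that lies between $g^-$ and $g^+$ in some direction is replaced by the segment between its ends, which joins the local graph. The regions of the children are the portions of $B^\circ$ that remain after deleting the open slabs $g^-<x_j<g^+$. Each child inherits the parts in its region. The invariant is preserved, and every waiting demand that the split separates has been abandoned.

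\subparagraph{The number of pieces.}
A box inherits fewer than $M$ original ends, and it acquires at most $2M$ new ones. Any other end lies on a hyperplane $x_j=g^\pm$ of an ancestor. The region of the box contains this end and lies on one side of the hyperplane, so the hyperplane supports the region. At most $2d$ distinct axis-parallel hyperplanes support the region, and each accounts for $O(M)$ ends. Thus every box has $O(M)$ pieces.

It follows that each local graph has $O(M^3)$ edges. Moreover, each piece at $B$ has a \emph{route} between its ends with $O(M^2)$ steps, each of which is an edge of the local graph or a piece of a child.

\subparagraph{The cost before rounding.}
The regions of the leaves are disjoint. So the graphs from Lemma~\ref{lem:few} have total weight at most $\|N^*\|$. The pieces on one level have total length at most $\mu(H)$, so the segments in the slabs have total weight $O(h\mu(H)/L)$. A demand $e$ waits only at levels with $s_i\geq K\mu(e)$. Summing~\eqref{eq:abandon} over the tree shows that the abandoned demands have total $\mu$-weight $O((1/K+h/L)\mu(H))$.

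In a cleared box, the local graph has weight $O(k^{2d}s+Ms/k)=O(Ms/k)$. Each route exceeds the length of its piece by $O(s/k)$, for a total of $O(Ms/k)$. Every portion of $P_e$, and each of its two ends, is removed by at most one clearing, and this happens in a box with $s\leq\frac32K\mu(e)$. The clearing rule therefore gives
\[\sum_{B\text{ cleared}}Ms\leq(1+3K)\,\mu(H).\]
Both the weight and the extra route length due to clearing are $O(K\mu(H)/k)$.

\subparagraph{Rounding the points.}
Let $r_i$ map each point to a nearest point of $G_i$. It maps the closure of a box of level $i$ into itself. In a box of level $i$, apply $r_{i+1}$ to the vertices of the local graph and to the ends of the children's pieces. For each end $x$ of a piece of this box, add a segment from $r_{i+1}(x)$ to $r_i(x)$ if the piece is inherited, or to $x$ if it is new. Extend the route by these segments. The weight of the local graph and the total length of the local edges on all routes increase by $O(M^3w_i)$.

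The boxes of level $i$ that are not leaves are disjoint, have sides $\Theta(s_i)$, and contain points of $S$. So there are $O(1+W/s_i)$ of them, and the sum of $w_i$ over all boxes of the tree is $O((KT+h)W/L)$.

Expand the route of each demand $e$ that is not abandoned, recursively, into edges of local graphs. Its length is at most $\|P_e\|+z_e$, for numbers $z_e\geq0$ with
\[\sum_e z_e=O(Z),\qquad\text{where }Z=\frac{K\mu(H)}{k}+\frac{M^3(KT+h)W}{L}.\]
Abandon also the demands with $z_e>\eta\mu(e)/2$, and discard their pieces. Their total $\mu$-weight is $O(Z/\eta)$. Every remaining demand has an expanded route of length at most $(1-\eta/2)\mu(e)$.

\subparagraph{Rounding the lengths.}
We turn inherited pieces into requests, from the leaves upward. If the rounded ends $p,q$ of a piece coincide, it needs no request and counts as having length zero. Otherwise, compute the length of its route, using the lengths already assigned to the children's pieces. This length is at least $\|pq\|\geq w_h$. Round it up to a number $\lambda$ of the form $w_h(1+1/L)^j$, and issue the request $(p,q,\lambda)$.

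These roundings increase each expanded route by a factor of at most $(1+1/L)^h$, which is at most $1+\eta/4$ for $L\geq8h/\eta$. Hence $\lambda\leq\mu(e)\leq s_0$ for every request that comes from a demand $e$. In the box where $e$ is due, its route has length at most $(1+\eta/4)(1-\eta/2)\mu(e)\leq(1-\eta/4)\mu(e)$. An abandoned demand is either bought by a split that separates its ends, or it reaches a box where it is due. In the latter case we add its segment to the local graph.

We have constructed valid moves for all boxes of the tree. Their total cost is at most
\[\|N^*\|+O\left(\Big(\frac1K+\frac hL+\frac{K}{\eta k}\Big)\mu(H)+\frac{M^3(KT+h)}{\eta L}\,W\right).\]
Recall that $\mu(H)=O_*(W)$, independently of $K$, $M$, and $L$. Choose a sufficiently large $K=O_*(1)$, then a sufficiently large $M=O_*(1)$, which determines $k$, and finally a sufficiently large $L=O_*(h)$. The error term is then at most $\delta W$.
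\end{proof}

\section{Conclusions}\label{sec:cons}

We have shown that, in fixed dimension, the minimum weight of a Steiner spanner is uniformly continuous in the stretch away from $1$, and that it can be approximated to any precision in near-linear time. Several questions remain.

Our running time is polynomial only for fixed $\eps$ and $\delta$, and its dependence on them is severe. Is there an approximation scheme that is polynomial in both $n$ and $1/\eps$? A related geometric question is whether Theorem~\ref{thm:short} holds with $\eta=c(d,\delta)\,\eps$. Such a bound would presumably require a directional analysis in the spirit of~\cite{BT21}.

We require the output to be connected even when some deadlines are infinite. Without this requirement, the problem contains the Euclidean Steiner forest problem, and Lemma~\ref{lem:demands} no longer applies. Finally, the problem with general deadlines is NP-hard because it contains the Steiner tree problem, but we have not proved hardness for a fixed uniform stretch.

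\end{document}
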